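# Almost linear solutions of quadratic equations in hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every solvable quadratic equation $Q=1$ in a hyperbolic group has a solution in which each variable has length at most $|Q|^{1+o(1)}$. The exponent $1$ is optimal. The result covers non-orientable equations, quadratic systems, groups with torsion, and groups hyperbolic relative to abelian subgroups. The main ingredient is a proof of Negami's joint crossing number conjecture up to a factor $g^{o(1)}$, where $g$ is the genus. We also show that solvability of quadratic equations is NP-hard in every finitely generated acylindrically hyperbolic group, and NP-complete in every non-elementary hyperbolic group.

## 1. Introduction

Let $\Gamma$ be a group with a finite generating set $X$ and word length $|\cdot|_X$. A *quadratic system* $Q$ is a finite list of equations $W=1$, written in the generators and in variables, in which each variable occurs exactly twice in total. Its total length is $|Q|$.

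Write each equation around a polygon and glue the two sides carrying each variable. This gives a compact surface whose boundary edges are the coefficient letters. Let $g(Q)$ be the largest Euler genus of a component. It is at most the number of variables.

### Previous results

The best previous bounds that I know on the length of each variable in a shortest solution of an arbitrary quadratic equation are as follows.

| Groups | Orientable | Non-orientable | Source |
|---|---|---|---|
| free | $O(\lvert Q\rvert^2)$ | $O(\lvert Q\rvert^3)$ | Lysenok–Myasnikov [LM] |
| torsion-free hyperbolic | $O(\lvert Q\rvert^3)$ | $O(\lvert Q\rvert^4)$ | Kharlampovich–Mohajeri–Taam–Vdovina [KMTV] |
| toral relatively hyperbolic | $O(\lvert Q\rvert^5)$ | $O(\lvert Q\rvert^{12})$ | [KMTV] |

Kharlampovich and Vdovina [KV] proved a linear bound for orientable equations in standard form over free groups. Duncan and Fulthorp [DF] obtained linear bounds over hyperbolic groups with constants depending on the genus.

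Solvability is NP-complete in non-abelian free groups [KLMT] and in non-cyclic torsion-free hyperbolic groups [KMTV]. For hyperbolic groups with torsion it is in PSPACE [CE].

### New results

Put
$$\Lambda(g)=\exp\sqrt{\log(g+16)\,\log\log(g+16)}.$$
Every fixed power of $\Lambda(g)$ is $g^{o(1)}$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $\Gamma$ be hyperbolic, or more generally finitely generated and hyperbolic relative to finitely many finitely generated abelian subgroups. Torsion is allowed. Then there is $N=N(\Gamma,X)$ such that every solvable quadratic system $Q$ has a solution $\phi$ with*
$$|\phi(x)|_X\le N\,\Lambda(g(Q))^{C}\,|Q|\qquad\text{for every variable }x.$$
*In particular, $|\phi(x)|_X=O_\varepsilon(|Q|^{1+\varepsilon})$ for every $\varepsilon>0$.*

Thus all six exponents in the table become $1+o(1)$. No exponent below $1$ is possible: in $F(a,b)$, each of $x^2=a^{2k}$ and $x^{-1}bx=a^{-k}ba^k$ forces $|x|\ge k$.

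Theorem 1 rests on a topological result.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $S$ be a compact connected surface of Euler genus $g$. Let $A,B$ be finite graphs embedded in $S$, meeting $\partial S$ only in vertices and having no common vertex on $\partial S$. Then there is a homeomorphism $h$ of $S$, fixing $\partial S$ pointwise, such that $A$ and $h(B)$ are in general position and each edge of $A$ crosses each edge of $h(B)$ at most $\Lambda(g)^C$ times.*

Negami [Ne] proved that $O(g\,|E(A)|\,|E(B)|)$ crossings in total suffice on closed surfaces, and conjectured that the factor $g$ can be removed. Fuladi, Hubard and de Mesmay [FHM] corrected the non-orientable case. Theorem 2 reduces the factor to $g^{o(1)}$. I do not prove Negami's conjecture itself, or an exactly linear bound in Theorem 1 for unbounded genus.

**Theorem 3.** *Solvability of quadratic equations is NP-hard in every finitely generated acylindrically hyperbolic group. It is NP-complete in every group as in Theorem 1 that is not virtually cyclic and whose peripheral subgroups are proper. This includes all non-elementary hyperbolic groups.*

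To prove Theorem 2, we distribute the genus among about $m^2$ subsurfaces so that each edge visits only $O(m)$ of them. If the subsurfaces for $A$ and $B$ are matched at random, any two edges visit few common subsurfaces, and we can recurse. A related square-root saving appears in Parlier's recent bound for the total length of pants decompositions [Pa], which we do not use.

## 2. Graphs on surfaces

Graphs are finite, tamely embedded, and meet the boundary only in vertices. We use small perturbations to achieve general position without comment. In Sections 2 and 3, implied constants are absolute. Until Section 3.3, the surface $S$ is connected and oriented, and *genus* means the number of handles.

A homeomorphism is *admissible* if it fixes the boundary pointwise. Define
$$\operatorname{cr}(A,B)=\min_h\ \max_{a\in E(A),\,b\in E(B)}|a\cap h(b)|,$$
where $h$ is admissible and $h(B)$ is in general position with $A$. This quantity is symmetric in $A$ and $B$.

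Let $Y$ be a piece obtained by cutting $S$ along a multicurve. Write $A|_Y$ for the induced graph on $Y$, and $w_Y(a)$ for the number of its edges that come from the edge $a$. The notation $w_Y\le t$ means that this holds for every edge.

Admissible homeomorphisms of the pieces glue together. Hence some admissible $h$ satisfies, for all edges $a,b$,
$$|a\cap h(b)|\le\sum_Y w_Y(a)\,w_Y(b)\,\operatorname{cr}(A|_Y,B|_Y).\tag{1}$$

A *block* is a connected subsurface of the interior of $S$ that has one boundary circle and contains no vertex of the graph under consideration. If the genera of disjoint blocks $Y_i$ sum to the genus of $S$, their complement $P$ is connected and planar, and
$$w_P(a)\le 1+\sum_i w_{Y_i}(a).$$
By the classification of surfaces, two such families with the same genera are related by an admissible homeomorphism.

**Lemma 2.1.** *If $S$ has genus $g$, it contains a block $Y$ of genus $g$ with $w_Y\le1$. It is a thin neighbourhood of a graph $R$ crossing each edge of $A$ at most once.*

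*Proof.* Collapse each boundary circle to a vertex. Extend $A$ to a cellular graph without subdividing its edges, and take the dual graph. Successively delete dual edges that separate distinct faces until one face remains. The resulting graph is $R$. ∎

The next two lemmas use the simultaneous drawing idea of Erten and Kobourov [EK], applied to arcs in [MSTW].

**Lemma 2.2.** *Let $A$ be a family of disjoint proper arcs in a planar surface $P$ with $r\ge1$ boundary circles. The circles can be numbered so that the following holds for any integers $y_1,\dots,y_r$. There is an orientation-preserving identification of $P$ with $\mathbb R^2\cup\{\infty\}$ minus small discs centred at $(i,y_i)$, under which each arc meets a rectangle containing these discs in at most four vertical segments.*

*Proof.* Collapse the circles to points and take a spanning tree of the dual graph above. Add a pendant edge to each of the $r$ points, without further crossings. Walking around this tree gives a simple closed curve through the $r$ points that crosses each arc at most twice.

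A thin strip along this curve, with a small gap removed, is a rectangle. Each arc meets it in at most two transversals and two end segments. Restore the holes and choose coordinates making these segments vertical. A homeomorphism preserving each vertical line then moves the holes to the prescribed heights. ∎

**Lemma 2.3.** *On a planar surface, $\operatorname{cr}(A,B)\le29$.*

*Proof.* Remove small discs or half-discs around all vertices, so that $A$ and $B$ become families of disjoint proper arcs. Lemma 2.2 gives two numberings of the holes. Place each hole at the point whose coordinates are its two numbers. Use vertical segments for $A$ and horizontal segments for $B$, in the same rectangle.

Two arcs cross at most $16$ times in the rectangle. Each arc has at most three components in the complementary disc. Straightening these to chords gives at most $9$ further crossings.

We have obtained an orientation-preserving homeomorphism that preserves each boundary circle. Correct it to the identity on the boundary by linear interpolation in thin collars, moving each point by less than a full turn. This adds at most one crossing for each pair of ends, hence at most $4$ for each pair of arcs. ∎

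Call $A$ *flat* if some multicurve crosses each edge at most once and cuts $S$ into planar pieces. After discarding curves along a spanning tree of the adjacency graph of the pieces, there are exactly $g$ curves and their complement is connected and planar.

Any two such systems of $g$ curves are related by an admissible homeomorphism. So (1) and Lemma 2.3 give
$$\operatorname{cr}(A,B)\le116\qquad\text{if $A$ and $B$ are flat.}\tag{2}$$
In genus one every graph is flat: use a cycle of the graph $R$ in Lemma 2.1.

For a flat graph $A$, cut along the $g$ curves, remove small neighbourhoods of the vertices of $A$, and apply Lemma 2.2. We call the result the *vertical model* of $A$. Each edge contributes at most eight vertical segments. The two holes coming from one of the $g$ curves form a *handle*.

**Lemma 2.4.** *If $S$ has genus $g=g_1+\dots+g_r$, it contains disjoint blocks $Y_i$ of genus $g_i$ with $w_{Y_i}\le8$. If $A$ is flat, each $A|_{Y_i}$ can be taken flat.*

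*Proof.* For $g_i=0$ use a small disc missing $A$, so assume that all $g_i$ are positive.

Suppose first that $A$ is flat. Divide the handles into groups of sizes $g_i$. In the vertical model, put the holes of group $i$ at height $i$ and all other holes at height $0$. Take the strip $|y-i|\le1/3$ of the rectangle and reglue its handles. This is $Y_i$.

In general, take $Y$ and $R$ from Lemma 2.1 and a spanning tree $T$ of $R$. Call the other $2g$ edges of $R$ *chords*. We use thin, strictly nested neighbourhoods $U$ of increasing subgraphs containing $T$. Each edge of $A$ meets each such $U$ in at most one interval. Moreover:

$(*)$ *The circles of $\partial U$ and the unused chords form a connected graph.*

Indeed, $Y\setminus R$ is connected, hence so is $Y\setminus\operatorname{int}U$, and the latter retracts onto this graph.

If $U$ is a block of genus less than $g$, adding an unused chord produces two boundary circles. By $(*)$, another chord joins them. Adding it gives a block whose genus is larger by one.

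We therefore obtain nested blocks of genera $g_1,\ g_1+g_2,\ \dots$. The successive layers have genera $g_i$ and satisfy $w\le2$. Apply Lemma 2.1 in each layer. ∎

Let $\mu_2(g)$ be the least number $\ge1$ that bounds $\operatorname{cr}(A,B)$ on all connected oriented surfaces of genus at most $g$. Define $\mu_1(g)$ in the same way with at least one graph flat, and $\mu_0(g)$ with both flat.

By (2), $\mu_0\le116$. Splitting into blocks of genus one and using (1) gives the crude estimate
$$\mu_2(g)=O((g+1)^2).\tag{3}$$

## 3. Proof of Theorem 2

### 3.1. Many blocks, few of them visited by any edge

**Proposition 3.1.** *Let $m\ge2$ be an integer, let $S$ have genus $g\ge2m^3$, and put $s=\lceil g/m^2\rceil$. For every graph $A$ there are disjoint blocks $Y_0,\dots,Y_M$ of total genus $g$, with $M=O(m^2)$, satisfying the following.*

1. *For $i\ge1$, the block $Y_i$ has genus at most $s$ and $w_{Y_i}=O(1)$. Also $w_{Y_0}=O(m)$.*
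2. *There is a family $\mathcal F$ of at most $g^8$ subsets of $\{1,\dots,M\}$, each of size $O(m)$, such that for every edge $a$ the set $\{i\ge1:a\cap Y_i\ne\emptyset\}$ lies in a member of $\mathcal F$.*
3. *The graph $A|_{Y_0}$ is flat.*

*If $A$ is flat, one may require instead of 3:*

3′. *The graphs $A|_{Y_i}$ are flat for $i\ge1$, and $Y_0$ has genus at most $2m^2$.*

*Proof of 1, 2, 3.* Take $Y$ and $R$ from Lemma 2.1. Prune leaves and suppress vertices of valence two, shrinking $Y$ accordingly. Then $R$ has at most $6g$ edges.

The arcs of $A|_Y$ crossing one edge of $R$ are parallel. An isotopy of $Y$ moves them arbitrarily close to a single arc, and blocks can be pulled back by this isotopy. We may therefore assume that there are at most $6g$ arcs. For property 2 it then suffices that each arc meets $O(m)$ blocks.

Use the tree, chords and nested neighbourhoods from Lemma 2.4, starting with a neighbourhood of $T$. We proceed in rounds. At the start of a round we have a block $U$ and $u$ unused chords. Stop if $u<4s$. Otherwise put $q=\lfloor\sqrt{u/s}\rfloor$, so that
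$$2\le q\le\sqrt2\,m\le s.$$

*Selecting chords.* On a circle just outside $\partial U$, choose $q$ disjoint intervals containing all $2u$ chord ends, with at most $3u/q$ ends in each. Call an unordered pair of intervals, possibly equal, *heavy* if at least $s$ chords join them.

The other pairs account for at most $sq(q+1)/2\le3u/4$ chords. So at least $u/4$ chords belong to heavy pairs.

Choose a maximal family of heavy pairs no two of which share an interval, and let $p$ be its size. Every chord of a heavy pair has an end in one of the at most $2p$ chosen intervals. Thus $2p\cdot3u/q\ge u/4$, and
$$p\ge q/24.\tag{4}$$

For each chosen pair select exactly $s$ of its chords. Together with its one or two intervals they form a connected graph $Z$. These $p$ graphs are disjoint, and each arc meets their union at most twice.

A thin neighbourhood of $Z$ has genus at most $s/2$. Lemma 2.1 gives a block of the same genus inside it. Each arc meets the union of these $p$ blocks in at most two intervals.

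*Removing the remaining genus of the layer.* Add all $ps$ selected chords to obtain $U'\supset U$. The layer $U'\setminus\operatorname{int}U$ is obtained, up to a collar, from neighbourhoods of the graphs $Z$ and of the unchosen intervals by attaching $q$ bands, one for each gap between intervals. Attaching a band increases total genus by at most one.

Hence the complement of the $p$ blocks in the layer has genus at most $q\le s$. This complement is connected and satisfies $w\le4$. Take one more block in it by Lemma 2.1. What remains of the layer is planar.

*Restoring a single boundary circle.* By $(*)$, some unused chords form a spanning tree on the circles of $\partial U'$. Add them to obtain $U''$. Then $U''$ is a block, and the layer between $U'$ and $U''$ is planar. Begin the next round with $U''$.

*Counting.* By (4), a round uses at least $\sqrt{us}/48$ chords. It therefore decreases $\sqrt{u/s}$ by at least $1/96$. Initially $\sqrt{u/s}\le\sqrt2\,m$, so there are $O(m)$ rounds.

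There are at most $2g/s\le2m^2$ graphs $Z$ in total, and each arc meets at most three of the selected blocks in each round. When the process stops, $Y\setminus\operatorname{int}U$ has genus $u/2<2s$ and satisfies $w\le2$. By Lemma 2.4, two more blocks of genus at most $s$ carry this genus. All the selected blocks together are $Y_1,\dots,Y_M$.

Let $Y^*$ be their complement in $Y$. Then $w_{Y^*}=O(m)$. The boundary circles of all the nested neighbourhoods cut $Y^*$ into planar pieces and cross each arc $O(m)$ times. Subdividing each original arc at $O(m)$ points thus makes the graph on $Y^*$ flat.

Lemma 2.4 with $r=1$ now gives a block $Y_0$ carrying the genus of $Y^*$, with $w_{Y_0}=O(m)$. It contains none of the subdivision points, so $A|_{Y_0}$ is flat.

*Proof of 1, 2, 3′.* In the vertical model, choose $m$ disjoint vertical columns containing the $2g$ holes that belong to handles, with at most $\lceil2g/m\rceil\le2ms$ of these holes in each.

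Classify the handles by the unordered pair of columns containing their holes. Divide each class into groups of size $s$ and at most one smaller group. There are $M\le g/s+m^2\le2m^2$ groups. At most $2m+m=3m$ groups involve any one column.

Put the holes of group $i$ at height $i$, and all holes not belonging to handles at height $0$. Intersect the strip $|y-i|\le1/3$ with the one or two columns involved in group $i$, and reglue the handles of that group. This gives disjoint connected subsurfaces on which $A$ is flat and $w\le8$. The genus of each is the size of its group, or one less. Lemma 2.4 gives a block $Y_i$ of the same genus inside it, with $A|_{Y_i}$ flat and $w_{Y_i}\le64$.

Each edge meets at most eight columns. This gives property 2, with at most $m^8$ sets of size at most $24m$. The complement of the $Y_i$ has genus at most $M$ and satisfies $w=O(m)$. Lemma 2.1 supplies $Y_0$. ∎

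### 3.2. Matching and recursion

**Lemma 3.2.** *Let $(Y_i)$ and $(Y'_j)$ be families given by Proposition 3.1 for $A$ and $B$, with the same $m$. There are integers $g_{ij}\ge0$ whose row sums are the genera of the $Y_i$ and whose column sums are the genera of the $Y'_j$, with the following property. For any edges $a$ of $A$ and $b$ of $B$, only $O(\log g)$ pairs $i,j\ge1$ satisfy*
$$g_{ij}>0,\qquad a\cap Y_i\ne\emptyset,\qquad b\cap Y'_j\ne\emptyset.$$

*Proof.* List the genera of $Y_1,\dots,Y_M$. Append at most $m^2$ integers, each at most $s$, whose sum is the genus of $Y_0$. Discard zeros. The list has $O(m^2)$ terms and sum $g$, so its mean $\bar x$ is at least a constant multiple of $s$.

Order the terms so that the $t$-th partial sum always differs from $t\bar x$ by at most $s$. To do this, choose next a term $\ge\bar x$ when the current sum is at most $t\bar x$, and a term $\le\bar x$ otherwise. Any $t$ consecutive terms then have sum at least $t\bar x-2s$.

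Lay the terms out as consecutive intervals of $\{1,\dots,g\}$. This gives a partition into sets $E_i$, where $|E_i|$ is the genus of $Y_i$ and $E_i$ is an interval for $i\ge1$.

Divide $\{1,\dots,g\}$ also into $K=\lfloor g/s\rfloor\ge m^2/4$ consecutive *slots* of size $s$, and at most one shorter slot. Each $E_i$ with $i\ge1$ meets at most two slots. Each slot meets $O(1)$ of the $E_i$.

Construct sets $E'_j$ for $B$ in the same way, and move them by a uniformly random permutation of the $K$ full slots. Put $g_{ij}=|E_i\cap E'_j|$.

Fix one member from each of the two families $\mathcal F$. Each corresponds to $O(m)$ slots. The probability that they have at least $t$ full slots in common is at most
$$\binom{O(m)}{t}\left(\frac{O(m)}K\right)^t\le\frac{O(1)^t}{t!}.$$
For a suitable $t=O(\log g)$ this is less than $g^{-16}$. So some permutation gives $O(\log g)$ common slots for all pairs of members. Each common slot, including the short one, contributes $O(1)$ pairs $(i,j)$. ∎

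**Proposition 3.3.** *For $k=1,2$, every integer $m\ge2$ and every real $g\ge2$,*
$$\mu_k(g)\le O(\log g)\,\mu_k(g/m)+O(m^{10})\,\mu_{k-1}(g).\tag{5}$$

*Proof.* By monotonicity it suffices to treat a surface of genus exactly $g$. If $g<2m^3$, use (3).

Otherwise apply Proposition 3.1 to $A$ and $B$. When $k=1$, assume that $A$ is flat and use 3′ for it. In all other cases use 3.

Take $g_{ij}$ from Lemma 3.2. By Lemma 2.4, choose disjoint blocks $Y_{ij}\subset Y_i$ and disjoint blocks $Y'_{ij}\subset Y'_j$ of genus $g_{ij}$, for all $g_{ij}>0$, preserving flatness where it holds. Move $B$ by an admissible homeomorphism so that $Y'_{ij}=Y_{ij}$. Apply (1) to these blocks and their planar complement.

Fix edges $a,b$. Only $O(\log g)$ blocks with $i,j\ge1$ meet both. Each has $w=O(1)$ for both graphs and genus at most $s\le g/m$. If $k=1$, then $A$ is flat on each. These blocks contribute the first term of (5).

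The sum of $w(a)$ over all pieces is
$$O(1)+O(m^2)\sum_iw_{Y_i}(a)=O(m^3),$$
and the same holds for $b$. It remains to show that $\operatorname{cr}=O(m^4)\,\mu_{k-1}(g)$ on each remaining piece.

- On the planar complement, $\operatorname{cr}\le29$.
- If $k=2$ and $i=0$ or $j=0$, one graph is flat, so $\operatorname{cr}\le\mu_1(g)$.
- If $k=1$, $i\ge1$ and $j=0$, both graphs are flat, so $\operatorname{cr}\le\mu_0(g)$.
- If $k=1$ and $i=0$, the genus is at most $2m^2$, so $\operatorname{cr}=O(m^4)$ by (3).

This proves (5). ∎

Iterate (5) with $m$ fixed until the genus is below $2$. For $g\ge16$ this gives
$$\mu_k(g)\le\bigl(O(\log g)\bigr)^{2+\log g/\log m}\,m^{10}\,\mu_{k-1}(g).$$
Take $m=\lceil\Lambda(g)\rceil$. Then $\mu_k(g)\le\Lambda(g)^{O(1)}\mu_{k-1}(g)$. Since $\mu_0\le116$, two applications prove Theorem 2 for orientable surfaces. Bounded $g$ is covered by (3).

### 3.3. Non-orientable surfaces

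We cut along an orienting curve, following the idea in [MSTW]. Let $S$ be non-orientable, and fix an orientation of each boundary circle. Call a multicurve *orienting* if its complement has an orientation that induces the fixed boundary orientations and reverses across the multicurve.

*There is a connected orienting curve crossing each edge of $A$ at most five times.* Collapse boundary circles and make $A$ cellular as in Lemma 2.1. Choose local orientations at the vertices, using the prescribed ones at the collapsed circles. Mark the midpoint of each edge along which they disagree.

Each face has an even number of marked sides. Join their midpoints in pairs by disjoint arcs. This gives a non-empty orienting multicurve $\gamma$ crossing each edge at most once.

Take a dual spanning tree and add branches inside faces so that it crosses every component of $\gamma$. The boundary $\tau$ of its neighbourhood meets every component of $\gamma$ and crosses each edge at most twice.

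Choose arcs of $\tau\setminus\gamma$ forming a spanning tree on the components of $\gamma$, and take band sums along them. Reversing the orientation inside the bands shows that the resulting connected curve is orienting. It crosses each edge at most $1+2\cdot2=5$ times.

*Any two connected orienting curves are related by an admissible homeomorphism.* The cut surface is connected, since otherwise $S$ would be orientable. It has one new boundary circle if the Euler genus of $S$ is odd, and two if it is even. Its genus is determined by $\chi(S)$.

The regluing map is an orientation-preserving free involution of the new boundary, exchanging the circles when there are two. Any two such involutions are conjugate by an orientation-preserving homeomorphism. This conjugacy, together with the identity on $\partial S$, extends over the cut surfaces and descends to $S$.

Now identify the orienting curves for $A$ and $B$ and apply (1). If $S$ has Euler genus $g$, we get $\operatorname{cr}(A,B)\le36\mu_2(g)$. Theorem 2 is proved. ∎

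## 4. Proof of Theorem 1

In this section, implied constants depend on $\Gamma$ and $X$.

Let $H_1,\dots,H_k$ be the peripheral subgroups, with $k=0$ in the hyperbolic case. Put
$$P=F(X)*H_1*\dots*H_k,\qquad \widehat X=X^{\pm1}\sqcup\bigsqcup_i(H_i\setminus\{1\}).$$
Let $\Delta$ be the Cayley graph of $\Gamma$ over $\widehat X$, with metric $d$ and word length $\|\cdot\|$. An $H_i$-edge in a closed path is *isolated* if no other $H_i$-edge of the path lies in the same left coset of $H_i$.

We use three standard facts from [O1]. The first is the definition of relative hyperbolicity, and the third follows from Lemma 2.27 there.

- **(R1)** There is a finite set $\mathcal R\subset\ker(P\to\Gamma)$ such that every word of length $\ell$ over $\widehat X$ that is trivial in $\Gamma$ is, in $P$, a product of $O(\ell)$ conjugates of elements of $\mathcal R^{\pm1}$.
- **(R2)** The graph $\Delta$ is $\delta$-hyperbolic for some integer $\delta\ge1$.
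- **(R3)** The label of an isolated edge in a closed path of length $\ell$ has $X$-length $O(\ell)$.

### 4.1. Conjugators

The next lemma is classical for hyperbolic groups. For related estimates in the relative case, see [Bu]. We prove the form we need.

**Lemma 4.1.** *There is $\kappa\ge1$ such that any conjugate elements $u,v$ have a conjugator $w$ with $\|w\|\le\kappa(\|u\|+\|v\|+1)$.*

*Proof.* Assume $u\ne1$. Choose $w$ with $w^{-1}uw=v$ and $\ell=\|w\|$ minimal. Let $p_0,\dots,p_\ell$ be a geodesic from $1$ to $w$. Put $p'_j=up_j$ and $u_j=p_j^{-1}up_j$.

The $u_j$ are distinct, since otherwise a subword of $w$ could be deleted. The elements $uw$ and $u^{-1}w$ are also conjugators, so they have length at least $\ell$. The triangle inequality then gives
$$|i-j|\le d(p_i,p'_j).\tag{6}$$

By thinness of quadrilaterals and (6), we have $\|u_j\|\le D:=4\delta+2$ on an interval $J$ that omits only $O(\|u\|+\|v\|+1)$ indices. It suffices to show that $|J|=O(1)$. This is immediate if $k=0$.

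For $j\in J$, let $q_j$ be a geodesic from $p_j$ to $p'_j$. Put $E=2D+2$, and consider only indices more than $E$ from the ends of $J$. Let $\sigma_j$ be the closed path formed by $q_{j-E}$, $q_j$ and the connecting segments of $p$ and $p'$. It has bounded length. No peripheral coset meets both $q_{j-E}$ and $q_j$, since they are at distance at least $2$. Recall also that a geodesic has at most two vertices in any peripheral coset.

Suppose that $p_jp_{j+1}$ and $p'_tp'_{t+1}$ are $H_i$-edges in the same coset. Then (6) forces $t=j$. Call such an index $j$ *linked*. We can take $q_j$ to be a single $H_i$-edge, and this edge is isolated in $\sigma_j$. By (R3), $|u_j|_X=O(1)$. So there are only $O(1)$ linked indices.

If $j$ is not linked, then $p_jp_{j+1}$ is either an $X$-edge or is isolated in the closed path bounded by $q_{j-E}$ and $q_{j+E}$. Its label, which is also the label of $p'_jp'_{j+1}$, has bounded $X$-length.

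Hence, for all but $O(1)$ indices $j\in J$, the two connecting segments of $\sigma_j$ can be replaced by $X$-paths of bounded length. Every peripheral edge of $q_j$ is isolated in the resulting closed path, so $|u_j|_X=O(1)$. Since the $u_j$ are distinct, $|J|=O(1)$. ∎

### 4.2. A cell decomposition of linear length

The components of the surface of $Q$ give independent systems, and a component without coefficients has the trivial solution. So assume that the surface $S$ is connected and that $Q$ is solvable, with $n\ge1$ variables and $c\ge1$ coefficient letters. Then $|Q|=2n+c$ and $1-\chi(S)\le n$.

A *labelled cellulation* is a cell decomposition of $S$ with the given labelled boundary edges, whose oriented interior edges are labelled by elements of $\Gamma$ so that every face reads $1$. Its *cost* is the sum of the lengths $\|\cdot\|$ of the interior labels. A solution of $Q$ gives a labelled cellulation.

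Shortening such a decomposition is an idea from the theory of Wicks forms; see [Cu, Ol, DF]. We need a bound that is uniform in $S$.

**Proposition 4.2.** *There is a labelled cellulation with one face and cost $O(|Q|)$.*

*Proof.* Choose one of minimum cost $L$. Delete edges separating distinct faces until one face remains. Remove interior vertices of valence one and suppress those of valence two. None of these operations increases the cost. By Euler's formula there are now at most $3(1-\chi(S))\le3n$ interior edges.

Write each interior label as a geodesic word over $\widehat X$. The boundary of the face then traces a closed path $\Pi$ of length $2L+c$ in $\Delta$. A *position* is a vertex of the face polygon subdivided into letters. Distances between positions are measured between their images in $\Delta$.

An interior edge $e$ of length $\ell=\ell_e$ gives two geodesic sides $e^+,e^-$. Parametrize both by $[0,\ell]$ so that $e^+(s)$ and $e^-(s)$ are the same point of $S$, and so that $\Pi$ traverses $e^+$ forwards.

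Joining two positions $p,q$ by a diagonal labelled $p^{-1}q$ splits the face into two faces reading $1$. We may then delete any segment separating them. Minimality gives:

$(**)$ *After inserting the diagonal, a segment of an interior edge with different faces on its two sides has length at most $d(p,q)$.*

Put $\varepsilon=1/(16\kappa)$, and call $e$ *long* if $\ell>4(\kappa+2)$.

**Claim.** *If $e$ is long, there is a position $z_e=e^+(s)$, with $\ell/4\le s\le3\ell/4$, whose distance from every position not on $e^+$ exceeds $\varepsilon\ell$.*

Suppose that $p=e^+(s)$, with $s$ in this range, is within $\varepsilon\ell$ of a position $q$ not on $e^+$. Insert the diagonal $pq$.

If $q$ is not on $e^-$, then $e^-$ lies in one face, while the two parts of $e^+$ lie in different faces. So one of $e[0,s]$ and $e[s,\ell]$ separates the faces. This contradicts $(**)$.

Thus $q=e^-(t)$. If $\Pi$ traverses $e^-$ forwards, both $e[0,\min(s,t)]$ and $e[\max(s,t),\ell]$ separate the faces. One of them has length at least $\ell/4$, again a contradiction.

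So $\Pi$ traverses $e^-$ backwards. The segment between $s$ and $t$ then separates the faces. Hence $|s-t|\le\varepsilon\ell$ and
$$d(e^+(s),e^-(s))\le2\varepsilon\ell.$$

If the claim fails, this holds at both $s_1=\lceil\ell/4\rceil$ and $s_2=\lfloor3\ell/4\rfloor$. Let $w$ be the label of $e[s_1,s_2]$. The face reads cyclically $wUw^{-1}V$, with $\|U\|,\|V\|\le2\varepsilon\ell$.

We may relabel this segment by any $w'$ satisfying $w'Uw'^{-1}V=1$. By minimality and Lemma 4.1,
$$\ell/2-2\le\|w\|\le\kappa(4\varepsilon\ell+1)=\ell/4+\kappa.$$
This is impossible for a long edge. The claim follows.

We now use the standard device of bounding area from below by integrating a 1-form. For each long edge put
$$r_e=\lfloor\varepsilon\ell_e/2\rfloor,\qquad f_e(x)=\max\{0,r_e-d(x,z_e)\},\qquad h_e(x)=d(x,e^+(0)).$$
These functions are $1$-Lipschitz. By the claim, at most one $f_e$ is non-zero at any vertex. For an oriented edge $xy$ of $\Delta$, define
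$$\omega(xy)=\sum_{e\text{ long}}\frac{f_e(x)+f_e(y)}2\,\bigl(h_e(y)-h_e(x)\bigr).$$
This is antisymmetric, and we extend it additively to paths.

Along $\Pi$, the term indexed by $e$ is supported on $e^+$, where $h_e$ increases by one at each step. Therefore
$$\omega(\Pi)=\sum_{e\text{ long}}r_e^2.$$

On a closed path of length at most $\rho$, at most $\rho$ indices $e$ contribute. Each contributes at most $\rho^2$ in absolute value, because we may subtract from $f_e$ its value at the initial vertex.

In a hyperbolic graph, every non-trivial closed edge path has a subpath of uniformly bounded length that can be replaced by a shorter one [BH, III.H.2.6]. So, as a 1-cycle, $\Pi$ is a sum of at most $2L+c$ closed paths of bounded length. It follows that $\omega(\Pi)=O(L+c)$.

Including the edges that are not long, we obtain $\sum_e\ell_e^2=O(L+c+n)$. By Cauchy–Schwarz,
$$L^2\le3n\sum_e\ell_e^2=O\bigl(n(L+c+n)\bigr).$$
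Hence $L=O(n+c)$. ∎

### 4.3. A picture of linear weight

Consider a graph $B$ on $S$ whose edges are transversely oriented and labelled by elements of $\Gamma$. A transverse path reads the product of the labels it crosses, with exponents given by the transverse orientations. Call $B$ a *picture* if:

- a small circle around each interior vertex reads $1$;
- the boundary vertices of $B$ have valence one, with exactly one in the interior of each coefficient edge and no others;
- each coefficient edge reads its own letter.

The *weight* of a picture is the sum of the $X$-lengths of its labels.

**Proposition 4.3.** *There is a picture of weight $O(|Q|)$.*

*Proof.* The face in Proposition 4.2 reads a word of length $O(|Q|)$ over $\widehat X$. By (R1), this word is a product in $P$ of $O(|Q|)$ conjugates of relators. Remove one disc from the face for each relator, obtaining a surface $S'$.

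The group $P$ is a free product of finitely generated abelian groups $P_i$: the peripheral subgroups and one infinite cyclic group for each letter of $X$. Write the relators in fixed finite generating sets of these factors. The boundary of $S'$ then carries $O(|Q|)$ letters.

Choose pointed complexes $K_i$ with $\pi_1K_i=P_i$. Join their base points to a common point by segments with midpoints $m_i$. The resulting complex $K$ has fundamental group $P$.

The identity in $P$ gives a map $S'\to K$ that spells the coefficients and relators on the boundary. We arrange that each boundary letter from $P_i$ runs once up the $i$-th segment, around a loop in $K_i$, and back. Make the map transverse to the points $m_i$, relative to the boundary, and cut along their preimages.

Let $\Sigma$ be a piece mapping to the $K_i$ side of $m_i$. Its boundary consists of the middle parts of some number $\nu$ of letters, together with arcs and circles mapped to $m_i$. Each boundary letter of $S'$ belongs in this way to exactly one piece. Ignore pieces with $\nu=0$, and write $P_i$ additively.

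If $\Sigma$ is orientable, join an interior vertex to its $\nu$ letters by a star. Label and transversely orient each edge to match its letter. The sum read around the vertex is, up to sign, the image of the oriented boundary of $\Sigma$ in $H_1(K_i)=P_i$. It is therefore zero.

If $\Sigma$ is non-orientable, first choose a one-sided simple loop at an interior vertex. Its complement is connected, so we can draw the star there. Since $\partial\Sigma$ is null-homologous modulo $2$, the sum $\sigma$ read on the star edges lies in $2P_i$.

As $P_i$ is finitely generated abelian and $\sigma$ has length at most $\nu$, there is $\tau$ of length $O(\nu)$ with $2\tau=-\sigma$. The two ends of a one-sided loop are read with the same sign. Labelling the loop by $\pm\tau$ therefore makes the vertex sum zero.

Finally, restore the removed discs. In each, join the edge ends to a central vertex, which then reads a relator or its inverse. Mapping all labels to $\Gamma$ gives a picture of weight $O(|Q|)$. ∎

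### 4.4. Reading off the solution

Let $A$ be the graph of variable edges on $S$, and let $B$ be the picture from Proposition 4.3. Take $h$ from Theorem 2. Since $h$ fixes the boundary, $h(B)$ is a picture of the same weight. Define $\phi(x)$ to be the element read along the edge $x$.

In a disc, the element read along the boundary is a product of conjugates of the elements read around the interior vertices and their inverses. Applying this to each polygon of $Q$ shows that $\phi$ is a solution.

The edge $x$ crosses each edge of $h(B)$ at most $\Lambda(g(Q))^C$ times. Hence
$$|\phi(x)|_X\le\Lambda(g(Q))^C\cdot\operatorname{weight}(B)\le N\Lambda(g(Q))^C|Q|.$$
Theorem 1 is proved. ∎

## 5. Proof of Theorem 3

The groups in Theorem 1 have polynomial-time word problem [Fa, Theorem 3.7]. By Theorem 1, solvability of quadratic systems in them is therefore in NP. If such a group is not virtually cyclic and its peripheral subgroups are proper, it is acylindrically hyperbolic [O2]. It remains to prove hardness.

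Let $G$ be finitely generated and acylindrically hyperbolic. We use two results.

- The group $G$ has a hyperbolically embedded subgroup $H=F\times E$, where $F=F(a,b)$ is free of rank two and $E$ is finite. This is [DGO, Theorem 2.24] together with [O2, Theorem 1.2].
- There is a finite set $\Phi\subset H\setminus\{1\}$ with the following property [Su, Theorem 2.5]. If $K\lhd H$ misses $\Phi$, then its normal closure $\overline K$ in $G$ is the free product of the subgroups $tKt^{-1}$, where $t$ runs through some left transversal $T$ of $H\overline K$ in $G$.

By residual finiteness, choose such a $K$ that is normal of finite index $M$ in $F$. Then $a^M,b^M\in K$.

Define a homomorphism $\pi:\overline K\to K$ on the free factors by $\pi(tut^{-1})=u$. Every $z\in G$ has the form $vth$, with $v\in\overline K$, $t\in T$ and $h\in H$. For $u\in K$,
$$\pi(zuz^{-1})=\pi(v)\,huh^{-1}\,\pi(v)^{-1}.\tag{7}$$
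Since $E$ commutes with $F$, this element is conjugate to $u$ in $F$.

We adapt the bin-packing equation of [KLMT]. The input consists of positive integers $r_1,\dots,r_s,B,k$ in unary. The question is whether the $r_j$ can be partitioned into $k$ classes, each of sum $B$. This problem is NP-hard because it contains 3-Partition [GJ].

With $[x,y]=xyx^{-1}y^{-1}$, consider
$$\prod_{j=1}^s z_j\,[a^M,b^{Mr_j}]\,z_j^{-1}=[a^{Mk},b^{MB}].\tag{8}$$
This quadratic equation can be written down in polynomial time.

Suppose that a packing exists. The identities
$$[xx',y]=x[x',y]x^{-1}[x,y],\qquad [x,yy']=[x,y]\,y[x,y']y^{-1}$$
express the right side of (8) as a product of conjugates of the required commutators. The factors can be reordered by changing the conjugators. So (8) is solvable.

Conversely, suppose that (8) is solvable in $G$. Apply $\pi$ to both sides and use (7). After one further conjugation we obtain a solution in $F$.

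An element of $[F,F]$ traces a closed path in the square lattice, and so has a winding-number function on the unit squares. Products add these functions, and conjugation translates them. Thus (8) yields a tiling of $[0,Mk]\times[0,MB]$ by integer translates of the rectangles $[0,M]\times[0,Mr_j]$, each used once.

Each tile meets exactly one of the vertical lines $x=Mi+\tfrac12$, for $0\le i<k$. The heights of the tiles meeting one line sum to $MB$. This gives the required packing. ∎
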